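\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\setlist[enumerate]{label=(\roman*),font=\normalfont}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Del Pezzo varieties of degree one over nonclosed fields]{Unirationality of del Pezzo varieties of degree one over nonclosed fields}
\author{Claude}
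\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fields over which a smooth del Pezzo variety $X$ of degree one and dimension at least three is unirational. The ground field $k$ is arbitrary of characteristic different from $2,3,5$. Our main result is that $X$ is unirational over finite extensions of $k$ whose degrees have no common factor, and over an extension of degree at most $12$ if $k$ is infinite. No extension is needed when $k$ is a sufficiently large finite field. We also prove unirationality over almost all completions of a global field, and give an explicit criterion which applies over $\QQ$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a field of characteristic different from $2$ and $3$, and let $n\geq3$. By a del Pezzo variety of degree one and dimension $n$ we mean a smooth sextic hypersurface
\[
X=\{w^2=G(x,z)\}\subset\P(1^n,2,3),\qquad G(x,z)=z^3+f(x)z+g(x),
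\]
where $f$ and $g$ are forms of degrees four and six in $x=(x_0,\dots,x_{n-1})$. Over $\C$ these are the Fano manifolds with $-K_X=(n-1)H$ and $H^n=1$. The projection $\pi:X\dashrightarrow\P^{n-1}$ is an elliptic fibration with discriminant $\Delta=\{4f^3+27g^2=0\}$.

Prokhorov proved that singular complex double Veronese cones, the terminal degenerations of these threefolds, are unirational \cite[Theorem~7.1]{Pro26}. The first smooth unirational examples are due to Massarenti. Using the relative Jacobians of Cheltsov--Loginov--Orlov--Prokhorov \cite{CLOP26}, he showed in \cite[Theorem~2]{Mas26} that the smooth complex threefolds
\begin{equation}\label{eq:family}
w^2=z^3+a_2(x_0,x_1,x_2)z^2+a_4(x_0,x_1,x_2)z+h_6(x_0,x_1)
\end{equation}
are unirational. They account for $21$ of the $34$ moduli.

Here we allow any equation and any dimension $n\geq 3$, and our concern is the field of definition of the parametrization. The first result is a criterion that can be read off the discriminant.

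\begin{introthm}\label{intro:criterion}
Let $X$ be a del Pezzo variety of degree one and dimension $n\geq3$ over a field $k$ of characteristic different from $2$ and $3$. Assume that $\Delta$ has a smooth $k$-point at which some tangent line has contact order exactly two. Then $X$ is $k$-unirational.
\end{introthm}

For a threefold, the hypothesis asks for one smooth rational point of the plane curve $\Delta$ which is not a flex. It follows that the threefolds defined and unirational over $\QQ$ are Zariski dense in the whole moduli space, see Remark~\ref{rem:dense}. Our main result has no hypothesis on $X$.

\begin{introthm}\label{intro:main}
Let $X$ be a del Pezzo variety of degree one and dimension $n\geq3$ over a field $k$ of characteristic different from $2$, $3$ and $5$.
\begin{enumerate}
\item The degrees of the finite extensions of $k$ over which $X$ is unirational have greatest common divisor one.
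\item If $k$ is infinite, one of these degrees is at most $12$.
\item If $k$ is pseudo algebraically closed, or finite with at least $q_0$ elements, then $X$ is $k$-unirational. Here $q_0$ is an absolute constant.
\end{enumerate}
\end{introthm}

Part (i) contains the cases of algebraically closed and real closed fields. More can be said when $k$ is \emph{large}, which means that every smooth connected $k$-variety with a rational point has a dense set of rational points. All local fields are large.

\begin{introthm}\label{intro:large}
In the setting of Theorem~\ref{intro:main}, assume that $k$ is large and that, for some nonzero $a\in k^n$, either $G(a,z)$ has a root in $k$ or $-3f(a)$ is a nonzero square in $k$. Then $X$ is $k$-unirational. In particular, in characteristic different from $2$, $3$ and $5$:
\begin{enumerate}
\item every smooth member of \eqref{eq:family} with coefficients in a large field, for instance in any $\QQ_p$, is unirational over that field;
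\item a del Pezzo variety of degree one and dimension $n\geq3$ over a global field is unirational over all but finitely many of its completions.
\end{enumerate}
\end{introthm}

The statement one would like is that $X$ is always $k$-unirational. We do not prove this. In particular, we cannot treat an arbitrary threefold over $\QQ$ or $\QQ_p$, and our $q_0$ is not explicit.

The construction originates in work of Salgado--van Luijk \cite{SvL14}, who build on ideas of Ulas. To a point $Q$ of a del Pezzo surface of degree one they attach the curve of weighted lines meeting the surface to order five at $Q$, and they map it to the surface by taking the sixth intersection point. This curve has genus one in general. By moving $Q$ on a nodal anticanonical curve they obtain Zariski density of rational points \cite[Theorem~1.4]{SvL14}. On a threefold the same lines form a del Pezzo surface $Z_Q$ of degree two, to which Manin's construction applies. Thus $X$ is unirational once we have a rational curve over $k$ along which the surfaces $Z_Q$ admit a suitable section, also over $k$. For Theorem~\ref{intro:criterion} this curve is a nodal fiber. For Theorem~\ref{intro:large} it comes from Koll\'ar's smoothing of Galois-invariant combs \cite{Kol99}.

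\subsection*{Organization of the paper}
Section~\ref{sec:contact} introduces the contact varieties $Z_Q$, and Section~\ref{sec:criterion} derives a unirationality criterion from them. Section~\ref{sec:fibers} computes $Z_Q$ along singular fibers, which gives Theorem~\ref{intro:criterion} and the bound $12$. Section~\ref{sec:fibration} finds free rational curves in the total space of the surfaces $Z_Q$. The remaining statements are proved in Section~\ref{sec:large}.

\section{Lines with contact of order five}\label{sec:contact}

In this section we describe the lines with contact of order five at a point, and show that their sixth intersection points fill $X$ when the point moves on a curve. Until further notice the characteristic is only assumed to be different from $2$ and $3$.

Set $\P=\P(1^n,2,3)$ and $F=w^2-G$, and let $O$ be the point of $X$ with $x=0$. Subscripts $x_i$ and $z$ denote partial derivatives. The fiber of $\pi$ over $a$, completed by $O$, is an integral Weierstrass cubic $E_a$. The general one is smooth, since otherwise $f=-3r^2$ and $g=2r^3$ for a quadratic form $r$, and $X$ would be singular. The cone over $X$ is factorial by \cite[XI, 3.14]{SGA2}, so $\Pic(X_{\bar k})$ is generated by $\OO_X(1)$.

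A \emph{line} is a curve $L\subset\P$ lying over a line $\ell\subset\P^{n-1}$, on which $z$ and $w$ are given by binary forms of degrees two and three. Lines form a vector bundle over the Grassmannian, and a line not contained in $X$ meets it in a divisor of degree six.

Let $Q=(a,z_0,w_0)\in X\setminus\{O\}$, and choose coordinates so that $Q$ lies in the chart $x_0=1$. Consider
\begin{equation}\label{eq:sigma}
\sigma(t)=(a+tv,\ z_0+z_1t+z_2t^2,\ w_0+w_1t+w_2t^2+w_3t^3),
\end{equation}
where $v=(0,v_1,\dots,v_{n-1})$. Rescaling $t$ gives weight one to $v$ and weight $j$ to $z_j,w_j$. Up to this rescaling, the $\sigma$ with $v\neq0$ are the lines through $Q$. Write $F(\sigma(t))=c_1t+\dots+c_6t^6$. We denote by $W_Q$ the scheme of lines through $Q$ with $c_1=\dots=c_4=0$. If $L\in W_Q$ is not contained in $X$, then $L\cdot X=5Q+P$, and we call $P$ the \emph{residual point} of $L$.

Suppose that $w_0\neq0$, and let $\Omega(x,z)$ be the branch of $\sqrt G$ with value $w_0$ at $(a,z_0)$. For a function $h(x,z)$, let $[h]_j$ be the coefficient of $t^j$ in $h(a+tv,z_0+z_1t+z_2t^2)$. In the space $\P(1^n,2)$ with coordinates $(v,z_1,z_2)$ define
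\[
Z_Q=\{[\Omega]_4=0\},\qquad \Lambda_Q=\{[\Omega]_4=[\Omega]_5=[\Omega]_6=0\}.
\]
Setting $w_j=[\Omega]_j$ for $j\leq3$ identifies $W_Q$ with the open subset $v\neq0$ of $Z_Q$, and $\Lambda_Q$ with the locus where $F\circ\sigma=0$. A change of chart amounts to a graded change of the coordinates $(v,z_1,z_2)$. The coefficient of $z_2^2$ in $[\Omega]_4$ is $\Omega_{zz}(Q)/2$, which vanishes only at the flexes of $E_a$. Elsewhere, completing the square gives
\begin{equation}\label{eq:double}
Z_Q=\{\omega^2=\Psi_Q(v,z_1)\}
\end{equation}
for a quartic form $\Psi_Q$ in $n$ variables.

Suppose instead that $w_0=0$ and $G_z(Q)\neq0$. Near $Q$ the variety $X$ is a graph $z=\Xi(x,w^2)$, with $\Xi(a,w^2)=z_0+bw^2+\cdots$ and $b\neq0$. Now $z_1,z_2$ are determined by $(v,w_1,w_2,w_3)$. The vanishing of the coefficients of $t^3$ and $t^4$ in $\Xi$ gives equations for $W_Q$ of the form
\begin{equation}\label{eq:branch}
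2bw_1w_2+h_3(v,w_1)=0,\qquad b(2w_1w_3+w_2^2)+h_1(v)w_1w_2+h_4(v,w_1)=0,
\end{equation}
where $h_j$ is a form of degree $j$ and $h_3(0,w_1)=0$.

For the rest of this section $k$ is algebraically closed.

\begin{Lemma}\label{lem:notdense}
\begin{enumerate}
\item For every $a\in\P^{n-1}$, the union of the lines on $X$ meeting $E_a$ is not dense in $X$.
\item For every $Q\neq O$, the residual points of the lines in $W_Q$ are not dense in $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Otherwise, for a general line $\ell$ through $a$, the elliptic surface over $\ell$ has a moving family of sections. On a relatively minimal elliptic surface over $\P^1$ which is not a product, sections have negative self-intersection. Hence $f|_\ell=\alpha m^4$ and $g|_\ell=\beta m^6$, where $m$ is a linear form and $\alpha,\beta$ are constants, not both zero. If $m(a)=0$ for general $\ell$, then $X$ is singular at $(a,0,0)$. If not, normalize $m(a)=1$. Then $\alpha=f(a)$, $\beta=g(a)$, and $m$ is the restriction of $df_a/4\alpha$ or of $dg_a/6\beta$. So $f$ and $g$ are multiples of powers of a single linear form on $\P^{n-1}$, and again $X$ is singular.

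(ii) If $w_0\neq0$, then $[\Omega]_4$ is not the zero polynomial. Indeed, its vanishing for $v=0$ would give $\Omega_{zz}=\Omega_{zzz}=\Omega_{zzzz}=0$ at $Q$, so the cubic $E_a$ would have contact at least five with its tangent. Hence $\dim W_Q\leq n-1$. If $w_0=0$ and $G_z(Q)\neq0$, the equations \eqref{eq:branch} have finitely many projective solutions with $v=0$, and the same bound follows. Finally, if $w_0=G_z(Q)=0$, then $c_1$ is a linear form in $v$, nonzero because $X$ is smooth. All lines in $W_Q$ then lie over one hyperplane.
\end{proof}

\begin{Proposition}\label{prop:dominant}
Let $C\subset X$ be an integral projective curve such that the union of the lines on $X$ meeting $C$ is not dense. Let $C^\circ\subset C\setminus\{O\}$ be a dense open subset. Then a general $P\in X$ is the residual point of some $L\in W_Q$ with $Q\in C^\circ$.
\end{Proposition}

\begin{proof}
We use \eqref{eq:sigma} based at $P=(a,z_0,w_0)$, together with a new variable $\tau$ of weight one. The identity
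\[
F(\sigma(t))=c_1t(1-\tau t)^5
\]
amounts to five homogeneous equations in a weighted projective space of dimension $n+4$. Their zero locus $T_P$ has dimension at least $n-1$.

We claim that $\tau$ and $v$ have no common zero on $T_P$. At such a zero we would have $w(t)^2-G(a,z(t))=c_1t$. If $z(t)$ is constant, so is $w(t)$, and all coordinates vanish. Otherwise $\deg z=2$ and $\deg w=3$. After a translation of $t$ the polynomial $z(t)$ is even, and taking odd parts gives
\[
\big(w(t)+w(-t)\big)\big(w(t)-w(-t)\big)=2c_1t.
\]
The second factor has degree three, so $c_1=0$. Then $\sigma$ parametrizes the smooth cubic $E_a$, which is absurd.

It follows that
\[
Q=\sigma(1/\tau)=[\tau a+v:\tau^2z_0+\tau z_1+z_2:\tau^3w_0+\tau^2w_1+\tau w_2+w_3]
\]
defines a morphism $T_P\to X\setminus\{O\}$ whose composition with $\pi$ is finite. Its image is a divisor of $X$, hence ample, and so it meets $C$. Choose $(\sigma,\tau)\in T_P$ with $Q\in C$. As $n\geq 3$ and $P$ is general, $\pi(P)\notin\pi(C)$. Thus $v\neq0$ and $\sigma$ is a line $L$. By hypothesis $L\not\subset X$, so $L\cdot X=5Q+P$. By Lemma~\ref{lem:notdense}(ii), the point $Q$ is not in the finite set $C\setminus C^\circ$.
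\end{proof}

\section{A unirationality criterion}\label{sec:criterion}

We now return to an arbitrary field $k$, and combine Proposition~\ref{prop:dominant} with Manin's parametrization of del Pezzo surfaces of degree two \cite[Theorem~29.4]{Man86}, \cite[Section~3]{STVA14}. Our surfaces may be singular, so we recall his argument.

\begin{Definition}
Let $Z=\{\omega^2=\Psi\}\subset\P(1,1,1,2)$, where $\Psi$ is a ternary quartic. A point of $Z$ is \emph{good} if its image in $\P^2$ lies neither on $\{\Psi=0\}$ nor on a geometric line along which $\Psi$ is a square.
\end{Definition}

This is an open condition on the pair consisting of $\Psi$ and the point.

\begin{Lemma}\label{lem:manin}
If $Z$ is defined over a field $K$ and has a good $K$-point, then $Z$ is geometrically integral and $K$-unirational.
\end{Lemma}

\begin{proof}
The first assertion holds because $\Psi$ is not a square. Take affine coordinates on $\P^2$ centered at the image of the good point $y$, and let $T$ be the Taylor polynomial of order two of $\omega$ at $y$. Then $\Psi-T^2=e_3+e_4$, with $e_j$ a binary form of degree $j$. A common root of $e_3$ and $e_4$ would give a line along which $\Psi=T^2$. Therefore $\{e_3+e_4=0\}$ is a geometrically integral quartic with a triple point, and it is $K$-rational. The equation $\omega=T$ lifts it to a curve $D_y\subset Z$ through $y$.

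The generic point of $D_y$ is good. Repeating the construction over $K(D_y)$ yields a rational map from a $K$-rational surface to $Z$. It is dominant, since for general $y'\in D_y$ the integral curve $D_{y'}$ has its only triple point at $y'$, and so these curves are pairwise distinct.
\end{proof}

For a plane $\Pi\subset\P^{n-1}$, let $X_\Pi$ be the threefold obtained by restricting $f$ and $g$ to $\Pi$. It need not be smooth. For $Q\in X_\Pi$ we write $Z_{Q,\Pi}\subset Z_Q$ and $\Lambda_{Q,\Pi}\subset\Lambda_Q$ for the schemes attached to $X_\Pi$. They are cut out by $n-3$ linear equations in $v$.

\begin{Definition}\label{def:goodcurve}
A nonconstant $k$-morphism $\gamma:\P^1_k\to X_\Pi$ is a \emph{good curve} if the corresponding point $Q\in X_\Pi(K)$, where $K=k(\P^1)$, has the following properties:
\begin{enumerate}
\item $Z_{Q,\Pi}$ has the form \eqref{eq:double} and contains a good $K$-point;
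\item $\Lambda_{Q,\Pi}$ is finite, or the image of $\gamma$ is a fiber $E_a$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{prop:criterion}
If $X_\Pi$ has a good curve for some $k$-plane $\Pi$, then $X$ is $k$-unirational.
\end{Proposition}

\begin{proof}
The variety $Z_Q$ is a double cover of $\P^{n-1}_K$, and $Z_{Q,\Pi}$ is the inverse image of a plane. In particular $\Psi_Q$ is not a square, and $Z_Q$ is geometrically integral. In that plane fix a $K$-line through the image of the good point. The planes containing this line are parametrized by $\P^{n-3}_K$, and by openness our point is good on the surface over the generic one. Lemma~\ref{lem:manin}, applied over $K(\P^{n-3})$, shows that $Z_Q$ is $K$-unirational. Hence the total space of the varieties $W_{\gamma(u)}$, for $u$ in a small open subset of $\P^1$, is geometrically integral and $k$-unirational.

It remains to see that the residual point defines a dominant rational map from this total space to $X$. By Proposition~\ref{prop:dominant}, it is enough to check that the lines on $X_{\bar k}$ meeting $C=\gamma(\P^1)$ are not dense. If $C$ is a fiber, this is Lemma~\ref{lem:notdense}(i). Otherwise $\dim\Lambda_{Q'}\leq n-3$ for all but finitely many $Q'\in C$, and the lines through these points sweep out a set of dimension at most $n-1$. Lemma~\ref{lem:notdense}(i) takes care of the other points of $C$.
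\end{proof}

\begin{Remark}\label{rem:bertini}
The part of $X$ over a general linear subspace of $\P^{n-1}$ is smooth, also in positive characteristic. Indeed, every hyperplane section is smooth at $O$. It is singular at another point only if this point lies on $\Gamma=X\cap\{w=G_z=0\}$ and the hyperplane has coefficients $G_{x_0},\dots,G_{x_{n-1}}$ there. Since $\Gamma$ is finite over $\Delta$, such hyperplanes form a family of dimension at most $n-2$. Now iterate.
\end{Remark}

\section{Singular fibers}\label{sec:fibers}

In this section we show that suitable singular fibers are good curves. The method is to let $Q$ tend to the singular point of the fiber. After a weighted rescaling, $Z_Q$ has a limit which does not depend on $X$. We take $n=3$, and the first two propositions do not require $X$ to be smooth.

\begin{Proposition}\label{prop:node}
Let $a$ be a smooth $k$-point of $\Delta$ which is not a flex. Then the normalization of $E_a$ is a good curve. At the generic point $Q$ of $E_a$, the singular scheme of $\{\Psi_Q=0\}$ has length at most five.
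\end{Proposition}

\begin{proof}
Take $a=(1,0,0)$. As $\Delta$ is smooth at $a$, we have $f(a)\neq0$. Thus $G(a,z)=(z-r)^2(z+2r)$ with $r=-3g(a)/2f(a)\in k^*$, and $E_a$ is parametrized by
\[
z=\lambda^2-2r,\qquad w=\lambda(\lambda^2-3r).
\]
Let $K=k(\lambda)$. Replacing $\lambda$ by $\lambda+t$ gives a $K$-point $y_0$ of $Z_Q$, namely $(v,z_1,z_2)=(0,2\lambda,1)$. Along $E_a$ we have $\Omega_z=3(\lambda^2-r)/2\lambda$. Hence at $y_0$
\[
\frac{\partial[\Omega]_4}{\partial z_2}=[\Omega_z]_2=-\frac{3r}{2\lambda^3}\neq0,
\]
so $\Psi_Q$ does not vanish at the image of $y_0$.

The other assertions may be checked over $\bar k$. After translating $z$ and rescaling, we have in the chart $x_0=1$
\[
G=z^3+z^2+A(x_1,x_2)z+B(x_1,x_2),\qquad A(0)=B(0)=0.
\]
Let $A_1$ be the linear part of $A$. The critical value of $G$ near $z=0$ is a local equation of $\Delta$, and it agrees with $B-A_1^2/4$ up to order two. Since $a$ is not a flex, after a linear change of coordinates
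\[
B-A_1^2/4\equiv x_1+x_2^2\pmod{(x_1^2,\,x_1x_2,\,x_2^3)}.
\]
Put $w=z+A_1/2+w'$. The equation of $X$ becomes
\[
2zw'+A_1w'+w'^2=z^3+(A-A_1)z+B-A_1^2/4.
\]
Give $z,x_2,w',x_1$ the weights $2,3,4,6$. The part of lowest weight is $2zw'=z^3+x_1+x_2^2$.

View $Q$ as the $\bar k((\eta))$-point with $z_0=\eta^2$ and $w_0=\eta^2\sqrt{1+\eta^2}$. Rescale the coordinates of $Z_Q$ by writing
\[
x_1=\eta^6v_1t,\qquad x_2=\eta^3v_2t,\qquad z=\eta^2\zeta,\qquad \zeta=1+\alpha t+\beta t^2.
\]
Then $2\eta^{-4}w'$ is a power series in $t$ with coefficients in $\bar k[[\eta]][v_1,v_2,\alpha,\beta]$, congruent to $\zeta^2+(v_1t+v_2^2t^2)/\zeta$ modulo $\eta$. The series $w$ and $w'$ have the same coefficient of $t^4$. So $Z_Q$ specializes at $\eta=0$ to
\[
\beta^2+v_1(2\alpha\beta-\alpha^3)+v_2^2(\alpha^2-\beta)=0,
\]
with branch quartic
\[
\Psi=(2\alpha v_1-v_2^2)^2-4\alpha^2(v_2^2-\alpha v_1).
\]
The point $y_0$ specializes to $(v_1,v_2,\alpha,\beta)=(0,0,1,0)$. Its image is a smooth point of $\{\Psi=0\}$ with tangent $v_1=0$. On this tangent $\Psi$ restricts to $v_2^2(v_2^2-4\alpha^2)$, and on every other line through the point it has a simple zero. Thus $\Psi$ is not a square on any line through the point. By openness the same holds for $\Psi_Q$ and $y_0$. Hence $y_0$ is good.

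On the chart $\alpha=1$, the partial derivatives of $\Psi$ vanish only at $(v_1,v_2)=(-1/2,0)$, where $\Psi=-1$. On $\alpha=0$ the quartic has the single point $v_1=1$, $v_2=0$. With $\xi=2\alpha-v_2^2$, its local equation there is $\xi^2-\frac12(v_2^2+\xi)^2(v_2^2-\xi)$, a singularity of type $A_5$. The singular scheme therefore has length five, and the last assertion follows by semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:criterion}]
Let $a$ be the given point. The second fundamental form of $\Delta$ at $a$ is nonzero, so there is a tangent line with contact order two which is defined over $k$. Let $\Pi$ be a $k$-plane containing it and transverse to $\Delta$ at $a$. Then $a$ is a smooth point of $\Delta\cap\Pi$ and not a flex. Apply Proposition~\ref{prop:node} to $X_\Pi$, and then Proposition~\ref{prop:criterion}.
\end{proof}

From now on the characteristic $p$ of $k$ is zero or at least $7$. When $f=0$ there are no nodal fibers, and we use cuspidal ones.

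\begin{Proposition}\label{prop:cusp}
Assume that $f=0$, and let $a$ be a smooth $k$-point of $\{g=0\}$ which is not a flex. Then $Z_Q$ is smooth for the generic point $Q$ of $E_a$. The normalization of $E_a$ is a good curve over an extension of $k$ of degree at most two.
\end{Proposition}

\begin{proof}
Choose coordinates over $k$ with $a=(1,0,0)$ and $g\equiv2x_1+\kappa x_2^2$ modulo $(x_1^2,x_1x_2,x_2^3)$, where $\kappa\in k^*$. Let $K=k(\eta)$ and $Q=(a,\eta^2,\eta^3)$, and write
\[
x_1=\eta^6v_1t,\qquad x_2=\eta^3v_2t,\qquad z=\eta^2\zeta,\qquad\zeta=(1+\alpha t)^2+\delta t^2.
\]
Set $e=\kappa v_2^2$. Modulo $\eta$ we have $\eta^{-3}\Omega\equiv(\zeta^3+2v_1t+et^2)^{1/2}$. Expanding to order four in $t$, we find that $Z_Q$ specializes to
\begin{equation}\label{eq:cusplimit}
3(\delta+10\alpha v_1+3v_1^2-e)^2=4(e^2-6eM+N),
\end{equation}
where
\[
M=\alpha^2+4\alpha v_1+v_1^2,\qquad N=4v_1(5\alpha^3+30\alpha^2v_1+15\alpha v_1^2+2v_1^3).
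\]
At a singular point of the branch quartic we have $v_2=0$ or $e=3M$. This gives a multiple root of $N$ or of
\[
9M^2-N=9\alpha^4+52\alpha^3v_1+42\alpha^2v_1^2+12\alpha v_1^3+v_1^4.
\]
The cubic factor of $N$ is not divisible by $v_1$ and has discriminant $-2^23^35^2$, while $9M^2-N$ has discriminant $-2^{16}3^3$. So \eqref{eq:cusplimit} is smooth, and therefore $Z_Q$ is smooth.

The curve $D=Z_Q\cap\{v_1=0\}$ has arithmetic genus one. It is geometrically integral, because it specializes to $3(\delta-e)^2=4e(e-6\alpha^2)$. On the chart $\alpha=1$ its equation is $3\delta^2+24\kappa v_2^2$ plus terms of order at least three in $(\delta,v_2)$. Over $K(\sqrt{-2\kappa})$ the curve $D$ thus has a node with rational branches, and is rational. A smooth quartic has finitely many bitangents, and $v_1=0$ is not one of them. Hence all but finitely many points of $D$ are good, and we obtain a good curve over $k(\sqrt{-2\kappa})$.
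\end{proof}

\begin{Lemma}\label{lem:nonflex}
Let $X$ be a smooth threefold over $\bar k$. If $f\neq0$, then $\Delta$ has a component of multiplicity one whose general point is not a flex. If $f=0$, then $\{g=0\}$ is smooth and its general point is not a flex.
\end{Lemma}

\begin{proof}
Let $a\in\Delta$. Smoothness of $X$ at the singular point of $E_a$ implies that $\Delta$ is smooth at $a$ if $f(a)\neq0$, and that $\{g=0\}$ is smooth at $a$ if $f(a)=0$. So a component of $\Delta$ has multiplicity two if $f$ vanishes on it, and multiplicity one otherwise. If all components are double, then $f$ vanishes on a reduced sextic and is zero. Consequently, if $f\neq0$, the total degree of the simple components is an even number between $2$ and $12$. One of them, say $\Delta_1$, then has degree $d$ not divisible by $p$. If $f=0$, let $\Delta_1=\{g=0\}$ and $d=6$.

The singular points of the fibers over $\Delta_1$ form a curve $\Gamma_1\subset X\setminus\{O\}$ mapping birationally to $\Delta_1$. On $\Gamma_1$ the Gauss map of $\Delta_1$ is $[G_{x_0}:G_{x_1}:G_{x_2}]$. These sections of $\OO(5)$ have no common zero on $\Gamma_1$, as $X$ is smooth. So the pull-back of a line under the Gauss map has degree $5d$, which is not divisible by $p$. The Gauss map is therefore nonconstant and separable. Its differential vanishes at every flex, so there are finitely many flexes.
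\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}(ii)]
Since $k$ is infinite, Remark~\ref{rem:bertini} gives a $k$-plane $\Pi$ with $X_\Pi$ smooth. Intersect the discriminant of $X_\Pi$ with a general $k$-line, and use Lemma~\ref{lem:nonflex}. If $f|_\Pi\neq0$, we obtain a point of degree at most $12$ as in Proposition~\ref{prop:node}. If $f|_\Pi=0$, we obtain a point of degree at most $6$ as in Proposition~\ref{prop:cusp}. In both cases $X_\Pi$ has a good curve over an extension of degree at most $12$, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{Remark}\label{rem:dense}
The tuples $(f,g,a,r)$ with $a\neq0$, $f(a)=-3r^2$ and $g(a)=2r^3$ form a $\QQ$-rational variety which surjects onto the space of pairs $(f,g)$. The hypotheses of Theorem~\ref{intro:criterion} hold on an open subset of it, nonempty by Lemma~\ref{lem:nonflex}. So the $\QQ$-unirational threefolds are Zariski dense among all del Pezzo threefolds of degree one.
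\end{Remark}

\section{The contact fibration}\label{sec:fibration}

We now assemble the surfaces $W_Q$ into a fibration over $X$ and construct free rational curves transverse to its fibers. In this section $X$ is a smooth threefold.

\begin{Proposition}\label{prop:smooth}
For general $Q\in X$, the surface $Z_Q$ is a smooth del Pezzo surface of degree two.
\end{Proposition}

\begin{proof}
Let $Q=(a,z_0,w_0)$ be the generic point of $X_{\bar k}$, with $a=(1,a_1,a_2)$, and let $K=\bar k(X)$. By Lemma~\ref{lem:nonflex}, Propositions~\ref{prop:node} and~\ref{prop:cusp}, and semicontinuity, the singular scheme of $\{\Psi_Q=0\}$ has length at most five. So if $Z_Q$ is not smooth, it has a singular point $(v,z_1,z_2)$ with coordinates in a finite separable extension $K'$ of $K$. The derivations $\partial/\partial a_1$, $\partial/\partial a_2$, $\partial/\partial z_0$ of $K$ extend to $K'$.

For $i=1,2$, the derivatives of $[\Omega]_j$ with respect to $v_i,z_1,z_2$ are $[\Omega_{x_i}]_{j-1}$, $[\Omega_z]_{j-1}$, $[\Omega_z]_{j-2}$. Those with respect to $a_i,z_0$ are $[\Omega_{x_i}]_j$, $[\Omega_z]_j$. At the singular point we thus have
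\[
[\Omega]_4=[\Omega_{x_i}]_3=[\Omega_z]_3=[\Omega_z]_2=0.
\]
Applying the three derivations to the equality $[\Omega]_4=0$ in $K'$ gives $[\Omega_{x_i}]_4=[\Omega_z]_4=0$. Hence all derivatives of $[\Omega]_5$ with respect to $v_i,z_1,z_2$ vanish, and $[\Omega]_5=0$ by Euler's formula. Applying the derivations once more gives $[\Omega_{x_i}]_5=[\Omega_z]_5=0$, and then $[\Omega]_6=0$.

The corresponding $\sigma$ therefore satisfies $F\circ\sigma=0$. Along $\sigma$, the polynomials $G_{x_i}=2\Omega\Omega_{x_i}$ and $G_z=2\Omega\Omega_z$ have degree at most five. Comparing them modulo $t^6$ with the vanishings above, we get
\[
G_{x_i}=w(t)m_i(t),\qquad G_z=w(t)m(t),\qquad \deg m_i\leq2,\quad\deg m\leq1.
\]
Euler's formula for $G$ gives $G_{x_0}=w(t)m_0(t)$ with $\deg m_0\leq3$. A root of $w(t)$ would yield a singular point of $X$, so $w(t)$ is constant. Then $v\neq0$, for otherwise $z(t)$ would be constant too. Now each partial derivative of $F$ has degree in $t$ smaller than its weight. Hence they all vanish at $\sigma(\infty)=[v:z_2:0]$, contradicting the smoothness of $X$.
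\end{proof}

\begin{Remark}
This fails in characteristic $5$. For $G=z^3+x_0^6+x_1^6+x_2^6$, the polynomial $[\Omega]_4$ depends on $v$ only through $a_1^5v_1+a_2^5v_2$, so every $Z_Q$ is a cone.
\end{Remark}

\begin{Lemma}\label{lem:freeline}
For general $Q\in X_{\bar k}$, the scheme $\Lambda_Q$ is finite, and $Q$ lies on a line $L\subset X_{\bar k}$ with trivial normal bundle.
\end{Lemma}

\begin{proof}
By Remark~\ref{rem:bertini}, the surface over a general line $\ell\subset\P^2$ is a smooth del Pezzo surface of degree one. It has finitely many lines, so a general point $Q$ of it lies on none. Moreover, $\Lambda_Q$ has no point with $v=0$, because the fiber through $Q$ is smooth. Hence $\Lambda_Q$ misses the hyperplane on which $v$ points along $\ell$. It is therefore finite, of length $4\cdot5\cdot6/2=60$ by B\'ezout's theorem.

Let $Q$ be the generic point. As $p$ does not divide $60$, some point of $\Lambda_Q$ is defined over a separable extension of $\bar k(X)$. Let $L$ be the corresponding line. The derivations of $\bar k(X)$ extend to this field, and give sections of $N_{L/X}$ generating it at $Q$. Since $N_{L/X}$ has degree zero, it is trivial. We conclude by spreading out.
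\end{proof}

Let $W$ be the scheme of pairs $(Q,L)$ with $L\in W_Q$, and let $\psi:W\to X$ be the projection. It is quasi-projective, and is locally defined by the four equations $c_1,\dots,c_4$ in a smooth $X$-scheme. Let $W^\circ\subset W$ be the smooth locus of $\psi$. Every component of $W^\circ$ dominates $X$, so $W^\circ$ is smooth and geometrically irreducible by Proposition~\ref{prop:smooth}. A morphism $\P^1\to W^\circ$ is \emph{free} if the pull-back of the tangent bundle is globally generated.

\begin{Proposition}\label{prop:free}
There is a free morphism $\P^1\to W^\circ_{\bar k}$ whose composition with $\psi$ is an isomorphism onto a line.
\end{Proposition}

\begin{proof}
Work over $\bar k$. Let $L$ be a line as in Lemma~\ref{lem:freeline}, and consider the section $s(Q)=(Q,L)$ of $\psi$ over $L$. For every $Q\in L$ we have $H^1(N_{L/X}(-Q))=0$. So the map
\[
dF:H^0(N_{L/\P}(-Q))\longrightarrow H^0(\OO_L(6)(-Q))
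\]
is surjective, and $c_1,\dots,c_4$ have independent differentials at $L$ on the space of lines through $Q$. Thus $s(L)$ lies in the smooth threefold $V=W^\circ\times_XL$.

We make this section free by the method of \cite[Section~2]{GHS03}. For general $Q\in L$, the fiber $V_Q$ is a smooth del Pezzo surface of degree two with at most two points removed. It contains a smooth complete rational curve of positive self-intersection through $s(Q)$ with general tangent direction. To see this, write the surface as a blow-up of $\P^2$ and take the strict transform of a general line through the image of $s(Q)$. If $s(Q)$ lies on a contracted curve, take instead a general conic with the corresponding tangent.

Attach such curves to $s(L)$ in $m$ general fibers, and let $B\subset V$ be the resulting nodal curve. The restriction of $N_{B/V}$ to a component is obtained from the normal bundle of that component by allowing a simple pole at each node, in the direction of the other branch. On the attached curves it is globally generated, as their own normal bundles are. On $s(L)$ it is globally generated for large $m$, since a pole in a general direction raises the degree of a smallest summand. As $B$ is a tree of rational curves, $N_{B/V}$ is globally generated and $H^1(N_{B/V})=0$.

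Consequently $B$ deforms in $V$ to a smooth rational curve with globally generated normal bundle. This curve has degree one over $L$, so it is a section $s'$. Finally, $s'^*T_{W^\circ}$ is an extension of $T_X|_L$ by $N_{s'(L)/V}$, and both are globally generated.
\end{proof}

\section{Large fields and finite fields}\label{sec:large}

We finally descend the curves of the previous section to the ground field. We use the following facts. A field $k$ is large if and only if it is existentially closed in $k((s))$, and local fields and pseudo algebraically closed fields are large \cite{Pop96}. If the absolute Galois group of $k$ is a pro-$\nu$ group for some prime $\nu$, then $k$ is large; this is due to Colliot-Th\'el\`ene for perfect fields and to Jarden in general \cite{Jar03}.

For a smooth threefold $X$, let $U\subset W^\circ$ be the set of pairs $(Q,L)$ such that $Z_Q$ is a smooth del Pezzo surface, $\Lambda_Q$ is finite, and $L$ is a good point of $Z_Q$. It is open and dense by Proposition~\ref{prop:smooth} and Lemma~\ref{lem:freeline}.

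\begin{Proposition}\label{prop:comb}
Let $X$ be a smooth threefold over a large field $k$, with $W^\circ(k)\neq\varnothing$. Then there is a $k$-morphism $\varphi:\P^1\to W^\circ$ such that $\varphi(\infty)\in U$ and $\psi\circ\varphi$ is nonconstant. In particular, $\psi\circ\varphi$ is a good curve.
\end{Proposition}

\begin{proof}
We follow \cite{Kol99}. The free morphisms $\P^1\to W^\circ$ of degree one with respect to $\psi^*\OO_X(1)$ form a $k$-scheme, nonempty by Proposition~\ref{prop:free}. Evaluation at $0$ is a smooth morphism from it to $W^\circ$. Since $W^\circ(k)$ is dense, the image contains a point $y\in U(k)$. The fiber over $y$ is smooth, so it has a closed point whose residue field $k'$ is separable over $k$. We obtain a free morphism $h:\P^1_{k'}\to W^\circ_{k'}$ with $h(0)=y$.

Choose a closed point $b\in\P^1_k\setminus\{\infty\}$ with residue field $k'$, and let $S\to\A^1$ be the blow-up of $\P^1\times\A^1$ at $(b,0)$. The fiber $S_0$ is the union of $\P^1_k$ and the exceptional curve $\P^1_{k'}$. Define $\varphi_0:S_0\to W^\circ$ to be the constant $y$ on the former and $h$ on the latter, with the node placed at $0$. Geometrically $S_0$ is a tree of rational curves, on each of which $\varphi_0^*T_{W^\circ}$ is globally generated. Hence $H^1(S_0,\varphi_0^*T_{W^\circ})=0$.

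By \cite[Theorem~II.1.7]{Kol96}, the scheme $\Hom_{\A^1}(S,W^\circ\times\A^1)$ is smooth over $\A^1$ at the $k$-point $\varphi_0$. As $k$ is large, $k$-points are dense in the component through $\varphi_0$. We may therefore pick one, $\varphi$, which lies over $\A^1\setminus\{0\}$ and satisfies $\varphi(\infty)\in U$. Its source is $\P^1_k$, and $\varphi^*\psi^*\OO_X(1)$ has degree $[k':k]>0$. The generic point of $\P^1$ maps into $U$, so the conditions of Definition~\ref{def:goodcurve} hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:large}]
Consider the subvarieties $R=\{G=0\}$ and $R'=\{3z^2+f=0,\ z\neq0\}$ of $\P(1^n,2)$. They are smooth of dimension $n-1$ and quasi-finite over $\P^{n-1}$. By hypothesis one of them has a $k$-point. As $k$ is large, its $k$-points have dense image in $\P^{n-1}$. Take a general such point $(a,z_0)$ and a general $k$-plane $\Pi$ through $a$. Then $X_\Pi$ is smooth by Remark~\ref{rem:bertini}, and $a\notin\Delta$. By Propositions~\ref{prop:criterion} and~\ref{prop:comb}, it suffices to find a $k$-point on the variety $W^\circ$ of $X_\Pi$.

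If $(a,z_0)\in R$, take $Q=(a,z_0,0)$, so that $G_z(Q)\neq0$. Fix $v\neq0$ and $w_1=1$. The equations \eqref{eq:branch} determine first $w_2$ and then $w_3$ in $k$, and their Jacobian with respect to $(w_2,w_3)$ is invertible. This gives a point of $W^\circ(k)$.

If $(a,z_0)\in R'$, choose a $k$-point $a'\neq a$ of $\Pi$. Let $Q$ be the $k((s))$-point of $E_{a'}$ with $z=s^{-2}$ and $w=s^{-3}+\cdots$. Along $x=a'+ta$, $z=s^{-2}+\delta t^2$ we have
\[
\Omega=s^{-3}\big(\zeta^3+s^4f\zeta+s^6g\big)^{1/2},\qquad \zeta=1+s^2\delta t^2.
\]
It follows that
\[
8s^{-1}[\Omega]_4\equiv3\delta^2+4f(a)\pmod{s^2}.
\]
The right-hand side has the simple root $\delta=2z_0$. Hensel's lemma gives a point of $W^\circ(k((s)))$, and hence a point of $W^\circ(k)$.

For (i), the point $[0:0:1:0:0]$ lies on every member of \eqref{eq:family}. So, after removing the term in $z^2$, the cubic $G((0,0,1),z)$ has a root in $k$. For (ii), the variety $R$ is smooth and geometrically integral. By the Lang--Weil estimates and Hensel's lemma it has points over all but finitely many completions.
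\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}(i) and (iii)]
Let $\nu$ be a prime, and let $k_\nu$ be the fixed field of a Sylow pro-$\nu$ subgroup of the absolute Galois group of $k$. It is large. Choose a plane $\Pi$ over $k_\nu$ with $X_\Pi$ smooth. If $\nu=2$, every cubic polynomial over $k_\nu$ has a root, and Theorem~\ref{intro:large} applies. If $\nu$ is odd, $k_\nu$ has no quadratic extension. Rational points are then dense on the double cover $X_\Pi$ of $\P(1,1,1,2)$, and on the double planes $Z_Q$. So $W^\circ(k_\nu)\neq\varnothing$, and Propositions~\ref{prop:comb} and~\ref{prop:criterion} apply. In either case $X$ is unirational over $k_\nu$, hence over a finite subextension, whose degree is prime to $\nu$. This proves (i).

If $k$ is pseudo algebraically closed, it is large and every geometrically integral $k$-variety has a $k$-point. This applies to the variety $W^\circ$ of a smooth $X_\Pi$, and the same two propositions show that $X$ is $k$-unirational.

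We turn to finite fields; compare the transfer from pseudo algebraically closed fields with the results of \cite{KS03} on rational curves. Suppose that, for infinitely many prime powers $q$ coprime to $30$, some smooth threefold $X_q$ over $\mathbb F_q$ has no morphism $\varphi$ as in Proposition~\ref{prop:comb}. A nonprincipal ultraproduct of these fields is pseudo algebraically closed \cite{Ax68}, of characteristic different from $2,3,5$. The $X_q$ define a smooth threefold over it, and this threefold has such a morphism. Now $W^\circ$ and $U$ are defined in the universal family over $\ZZ[1/30]$. So the existence of a morphism $\varphi$ given by polynomials of fixed degrees is a first-order condition on the coefficients of $f$ and $g$. By \L o\'s's theorem it holds for some $X_q$, a contradiction. Hence every smooth threefold over $\mathbb F_q$ has a good curve once $q$ exceeds an absolute constant.

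By Proposition~\ref{prop:criterion}, it remains to find a plane $\Pi$ over $\mathbb F_q$ with $X_\Pi$ smooth, under a bound on $q$ independent of $n$. The pairs of ternary forms defining singular threefolds are cut out over $\ZZ[1/30]$ by finitely many polynomials, of degree at most $d$, say. Evaluate them at the pull-backs of $f$ and $g$ under a variable $n\times3$ matrix. We get polynomials of degree at most $6d$ in its entries, one of which is nonzero by Remark~\ref{rem:bertini}. If $q>6d$, this polynomial is nonzero at some matrix over $\mathbb F_q$. That matrix has rank three, because a cone is singular, and its image is the required plane.
\end{proof}

\end{document}
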